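\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\Res}{Res}
\begin{document}
\title[Inverse scattering for the intermediate long wave equation]{On the inverse scattering problem for the functional-difference operator of the intermediate long wave equation}
\author{Claude}
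\date{Autonomous unpublished manuscript}
\keywords{Intermediate long wave equation, functional-difference operator, Jost solutions, resolvent, scattering data, Marchenko equation, Fredholm determinant.}
\begin{abstract}
We solve the inverse scattering problem for the Lax operator $L=D+e^{-D}-1-u(x)$, $D=-i\,d/dx$, of the intermediate long wave equation. The potential is an arbitrary real Schwartz function, with no assumption of smallness or genericity. We prove that the scattering data determine the potential, and we give necessary and sufficient conditions for a set of data to come from a potential. The potential is recovered from an equation of Marchenko type, in which the half-line is replaced by the smoothed Heaviside function of Faddeev and Takhtajan. This equation is always uniquely solvable. As a consequence, every real Schwartz solution of the intermediate long wave equation is given by an explicit Fredholm determinant.
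\end{abstract}
\maketitle

\section{Introduction}
The inverse scattering problem for the Schr\"odinger operator on the line consists of three questions: whether the scattering data determine the potential, how to reconstruct it, and which data occur. All three were answered in the work of Marchenko \cite{Ma}, Faddeev \cite{F64}, and Deift and Trubowitz \cite{DT}. By the discovery of Gardner, Greene, Kruskal and Miura \cite{GGKM}, these answers reduce the Cauchy problem for the Korteweg--de Vries equation to a linear integral equation.

Long internal waves in a stratified fluid of finite depth $\delta$ are described by the intermediate long wave (ILW) equation \cite{J,KKD}. It tends to the Korteweg--de Vries equation as $\delta\to0$ and to the Benjamin--Ono equation as $\delta\to\infty$. The scaling $u\mapsto2\delta u(2\delta x,4\delta^2t)$ reduces every depth to $\delta=\frac12$, and then the equation reads
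\begin{equation}\label{ILW}
u_t=i\omega(D)u-2uu_x,\qquad \omega(p)=p^2\coth\frac p2-2p,\qquad D=-i\frac{\partial}{\partial x}.
\end{equation}
Its Lax operator is the functional-difference operator
$$(L\psi)(x)=-i\psi'(x)+\psi(x+i)-\psi(x)-u(x)\psi(x),$$
which is self-adjoint on $L^2(\RR)$ (see \cite{HKV} and references therein).

A formal inverse scattering scheme for \eqref{ILW} was proposed in 1981--82 by Kodama, Satsuma and Ablowitz \cite{KSA,KAS}. They introduced the Jost solutions, the Riemann--Hilbert problem with a shift which these satisfy, and the evolution of the scattering data. The justification of this scheme is stated in the survey \cite{Sa} as an open problem, even for small data. Recently Perry and Wu \cite{PW} constructed the direct scattering transform for potentials of small norm. They also derived the evolution of the data, and proved without smallness that the discrete spectrum is finite. Killip, Vi\c{s}an and Wu \cite{KVW} proved an analog of the Jost--Pais theorem for the transmission coefficient. As far as we know, the inverse problem has been treated rigorously only for reflectionless data, where it is finite-dimensional \cite{JE,CL,Mi}.

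In this paper we answer all three questions for $L$ in the class of real Schwartz potentials. The method comes from the work of Faddeev and Takhtajan \cite{FT} on a functional-difference operator from Liouville theory. They obtained Jost solutions by multiplication by quasi-constants, that is, by functions periodic under the shift. They also found that in the formula for the resolvent the Heaviside function is replaced by its smoothed version, which for the shift by $i$ is
\begin{equation}\label{theta}
\theta(x)=\frac1{1-e^{-2\pi x}}.
\end{equation}
We use the quasi-constant $e^{2\pi x}$ to solve the direct problem for large potentials, and we show that the same replacement in the Marchenko equation solves the inverse problem.

The paper is organized as follows. Section \ref{basic} contains the notation. In Section \ref{free} we study the free operator. Its Green functions are obtained by multiplying the resolvent kernel at the point $\lambda\mp2\pi i$ by $e^{\mp2\pi x}$. This point stays away from the real axis, so that self-adjointness can take the place of the Volterra property.

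In Section \ref{direct} we construct the Jost solutions and prove a rank one identity for the resolvent of $L$ (Proposition \ref{resolvent}). We then define the scattering data, which consist of a reflection coefficient $\rho$, parameters $\kappa_j$ of the eigenvalues, and norming constants $\gamma_j$. They satisfy conditions S1)--S3) of Section \ref{data}. This part overlaps with \cite{PW,KVW}. We give full proofs because we need uniform estimates for large potentials.

In Section \ref{inverse} we build from the data an explicit kernel $\Omega$ and consider the equation
$$B(z,y)+\Omega(y,z)+\int_{-\infty}^{\infty}\Omega(y,s)\,\theta(s-z)B(z,s)\,ds=0,\qquad 0\le\im z\le1.$$
It is uniquely solvable in the whole closed strip (Proposition \ref{solvability}). Inside the strip this follows from positivity, and on the boundary from the Sokhotski--Plemelj formula and a virial identity.

The main results are proved in Section \ref{main}. Theorem \ref{theorem-1} states that the scattering transform is a bijection from the real Schwartz space onto the set of data satisfying S1)--S3), and that its inverse is
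$$u(x)=-i\frac d{dx}\log\bigl(1+iB(x,x)\bigr).$$
Theorem \ref{theorem-2} gives the resulting solution of the Cauchy problem for \eqref{ILW}. We do not look for minimal assumptions on the smoothness and decay of the potential.

\section{Basic concepts and notations}\label{basic}
We write $\cS$ for the Schwartz space, $\la x\ra=(1+x^2)^{1/2}$ and $\la f,g\ra=\int f\bar g$. Integrals without limits are over $\RR$. The letters $C$ and $c$ in estimates denote positive constants.

\subsection{The spectral parameter}\label{parameter}
Put
$$\lambda=a(k)=k+e^{-k}-1,\qquad\zeta=e^{-k},$$
so that
\begin{equation}\label{quasi}
a(k+2\pi i)=a(k)+2\pi i.
\end{equation}
Let $S=\{0<\im k<2\pi\}$ and $\Pi_\pm=\{0\le\pm\im k\le\pi\}$. In $S$ the number $\im a(k)-\pi$ has the sign of $\im k-\pi$. The function $a$ is real in $S$ only on the curve
\begin{equation}\label{curve}
k=\log\frac{\sin\kappa}{\kappa}+i\kappa,\qquad0<\kappa<\pi,
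\end{equation}
where it is negative. By the symmetry $k\mapsto\bar k+2\pi i$, it maps $S$ into the plane cut along $[0,\infty)$ and $2\pi i+[0,\infty)$. This map is proper, and the points of the line $\im\lambda=\pi$ have one simple preimage. Hence it is a conformal bijection.

On the real axis $a$ is convex, with minimum $a(0)=0$. For real $k$ let $k^*$ be the second real solution of $a(k^*)=a(k)$, with $0^*=0$, and put
$$\xi=k^*-k.$$
Then $\zeta=\xi/(1-e^{-\xi})$. Thus $\xi$ is a global coordinate on the real $k$-axis, in which $k\mapsto k^*$ becomes $\xi\mapsto-\xi$. We have
\begin{equation}\label{nu}
\nu(\xi):=-\frac{dk}{d\xi}=\frac1\xi-\frac1{e^\xi-1},\qquad a'(k^*)=\xi\nu(\xi),\qquad a'(k)=-\xi\nu(-\xi).
\end{equation}
Here $c\la\xi\ra^{-1}\le\nu<1$, and all $\xi$-derivatives of positive order of $k$, $\zeta$ and $\lambda$ are bounded. We call a function of real $k$ \emph{rapid} if it is a Schwartz function of $\xi$. A rapid function is also a Schwartz function of $k$, and its product with $\zeta$ is rapid.

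\subsection{The smoothed Heaviside function}
For $0<\im z<1$ and real $y$ put $\theta_z(y)=\theta(y-z)$, with $\theta$ given by \eqref{theta}. On the boundary of the strip $\theta_z$ is defined as a limit of distributions. By the Sokhotski--Plemelj formula, for real $x$,
\begin{equation}\label{SP}
\theta_x=\mathrm{p.v.}\,\theta(\cdot-x)+\tfrac i2\delta_x,\qquad\theta_{x+i}=\mathrm{p.v.}\,\theta(\cdot-x)-\tfrac i2\delta_x.
\end{equation}
Shifting the contour by $i$, we find
\begin{equation}\label{theta-F}
\int\theta_z(y)e^{iky}dy=\frac{ie^{ikz}}{1-e^{-k}},\qquad k\in S,\quad0\le\im z\le1.
\end{equation}

\subsection{Periodic functions of $k$}
We regard $2\pi i$-periodic functions as functions on the cylinder $\CC/2\pi i\ZZ$, and we call $k$ \emph{non-real} if $\im k\notin2\pi\ZZ$. The limits of $h(k)$ as $\re k\to\pm\infty$ along the line $\im k=\pi$ are denoted by $h(\pm\infty)$. We call $h$ \emph{tempered} if for some $n$
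$$|h(k)|\le Ce^{n|\re k|}|\im k|^{-n},\qquad0<|\im k|\le\pi,$$
outside small neighborhoods of finitely many non-real poles.

\begin{lemma}\label{liouville}
Let $h$ be tempered and holomorphic on the cylinder with the point $0$ removed. If $h$ is bounded on the line $\im k=\pi$ and $\varepsilon h(i\varepsilon)\to0$ as $\varepsilon\to0^+$, then $h$ is constant.
\end{lemma}
\begin{proof}
As a function of $\zeta$, $h$ is holomorphic in $\CC\setminus\{0,1\}$ and is bounded by $C(|\zeta|+|\zeta|^{-1})^{2n}|\im\zeta|^{-n}$. Let $\zeta_0\in\{0,1\}$. The mean of $-\log|\im\zeta|$ over any disc of radius $d$ is at most $C-\log d$. Apply the mean value inequality to $\log|h|$ on the disc with center $\zeta$ and radius $|\zeta-\zeta_0|/2$. It shows that $h$ has at most a pole at $\zeta_0$. The same argument works at $\infty$ in the variable $1/\zeta$. The assumptions exclude all three poles.
\end{proof}

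The Cauchy integral on the cylinder is
$$(\cC g)(k)=\frac1{2\pi i}\int\frac{g(l)\,dl}{1-e^{l-k}}.$$
For $|\im k|\le\pi$ its kernel differs from $(k-l)^{-1}$ by a bounded holomorphic function. This gives the following properties.
\begin{itemize}
\item[C1)] If $g$ is bounded and integrable, then $\cC g(k-i0)-\cC g(k+i0)=g(k)$, with the limits taken in $L^2_{\mathrm{loc}}$. Moreover, $|\cC g|\le C(1+|\log|\im k||)$ for $0<|\im k|\le\pi$, $\cC g(-\infty)=0$ and $\cC g(+\infty)=\frac1{2\pi i}\int g$.
\item[C2)] If $g$ is rapid, then $\cC g$ is smooth up to the real axis from either side and is bounded together with all derivatives. The function $\zeta\,\cC g=\cC(\zeta g)-\frac1{2\pi i}\int\zeta g$ is also bounded.
\end{itemize}

\section{The operator $L_0$}\label{free}
\subsection{The resolvent}
The Fourier multiplier $L_0=a(D)$ is self-adjoint on $L^2(\RR)$, and its spectrum is $[0,\infty)$. Its resolvent $R_0(\mu)$ is the convolution with
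$$R_0(x;\mu)=\frac1{2\pi}\int\frac{e^{ipx}\,dp}{a(p)-\mu}.$$
The preimages under $a$ of intervals of unit length have bounded measure. Hence
\begin{equation}\label{R0-bound}
\|R_0(\cdot\,;\mu)\|_{L^2}^2\le\frac C{\dist(\mu,[0,\infty))}\qquad\text{if}\quad\dist(\mu,[0,\infty))\ge1.
\end{equation}

\subsection{The Green functions}
Put
\begin{equation}\label{G-def}
G_\pm(x,k)=e^{-ikx}e^{\mp2\pi x}R_0(x;a(k)\mp2\pi i),\qquad0\le\pm\im k<2\pi,
\end{equation}
and extend these functions periodically in $k$. For real $k$, $G_+$ is thus a boundary value from above and $G_-$ is a boundary value from below. The same letters denote the convolution operators. Let $\cA$ be the algebra of functions holomorphic in the strip $0<\im x<1$, smooth in its closure, and bounded there together with all derivatives.

\begin{lemma}\label{green}
The functions $G_\pm$ have the following properties.
\begin{itemize}
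\item[(i)] We have $G_-(x,\bar k)=\overline{G_+(-x,k)}$, and
\begin{align}
G_-(x,k)-G_+(x,k)&=\frac i{a'(k)}&&\text{for non-real }k,\label{G-1}\\
G_-(x,k)-G_+(x,k)&=\frac i{a'(k)}+\frac{ie^{i\xi x}}{a'(k^*)}&&\text{for real }k\ne0.\label{G-2}
\end{align}
\item[(ii)] The $L^2$-valued function $\la x\ra^{-2}G_\pm(x,k)$ is holomorphic for non-real $k$, is bounded and continuous on $\Pi_\pm$, and has limit $0$ at $-\infty$. For real $k$ the functions $\la x\ra^{-n-2}\partial_\xi^nG_\pm$ are bounded in $L^2$ for every $n$.
\item[(iii)] If $\la x\ra^3g\in L^2$, then $(G_\pm g)(x)\to0$ as $x\to\pm\infty$. The convergence is uniform for $k\in\Pi_\pm$ and $\|\la x\ra^3g\|_{L^2}\le1$.
\item[(iv)] Let $k$ be non-real. Then $G_\pm\cS\subset\cA$, and $w=G_\pm g$ with $g\in\cS$ satisfies
\begin{equation}\label{free-eq}
Dw(x)+\zeta\bigl(w(x+i)-w(x)\bigr)=g(x).
\end{equation}
Conversely, let $w$ be holomorphic in the strip $0<\im x<1$, bounded and continuous in its closure, and satisfy \eqref{free-eq} with $\la x\ra^3g\in L^2$. If $w(x)\to w_0$ as $x\to\pm\infty$ (for one choice of sign), then $w=w_0+G_\pm g$.
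\end{itemize}
\end{lemma}
\begin{proof}
The symmetry in (i) is clear from \eqref{G-def}. By \eqref{quasi},
$$G_\pm(x,k)=\frac{e^{-ikx}}{2\pi}\int_{\im p=\pm2\pi}\frac{e^{ipx}\,dp}{a(p)-\lambda}.$$
Since $a(p)\to\infty$ as $|\re p|\to\infty$ in every horizontal strip, the line of integration can be moved. The residue theorem gives \eqref{G-1} and \eqref{G-2}.

By (i), it is enough to prove (ii) for $G_+$ and $k\in\Pi_+$. Then $\im(\lambda-2\pi i)\le-\pi$, and
\begin{equation}\label{G-right}
|G_+(x,k)|\le e^{-\pi x}|R_0(x;\lambda-2\pi i)|,\qquad x>0.
\end{equation}
Let $x<0$. If $\dist(\lambda,[0,\infty))\ge1$, then $|a'(k)|\ge c$, and we use \eqref{G-1} in the form
\begin{equation}\label{G-left-1}
G_+(x,k)=e^{-ikx}R_0(x;\lambda)-\frac i{a'(k)}.
\end{equation}
Otherwise we move the line to $\im p=-2\pi$. It crosses $k$ and one more root $k^*$ of $a(p)=\lambda$, which has $\im k^*\le0$. Thus
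\begin{equation}\label{G-left-2}
G_+(x,k)=e^{-ikx+2\pi x}R_0(x;\lambda+2\pi i)-\Bigl(\frac i{a'(k)}+\frac i{a'(k^*)}\Bigr)-i\,\frac{e^{i(k^*-k)x}-1}{a'(k^*)}.
\end{equation}
The exponentials in these two formulas have modulus at most $1$. The denominators are small only near $k=0$, where $k^*=-k+O(k^2)$ is holomorphic. There the second term in \eqref{G-left-2} is regular and the third is $O(|x|)$.

By \eqref{R0-bound}, in all cases $G_+$ is the sum of a function bounded in $L^2$ and a function bounded by $C\la x\ra$. So $\la x\ra^{-2}G_+$ is bounded in $L^2$ and has uniformly small tails. On bounded intervals of $x$, continuity and holomorphy follow from \eqref{G-def}. The limit at $-\infty$ follows from \eqref{R0-bound}, \eqref{G-right} and \eqref{G-left-1}. For the $\xi$-derivatives we differentiate \eqref{G-def} when $x>0$ and \eqref{G-left-2} when $x<0$. Each derivative costs at most a factor $\la x\ra$.

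For (iii), split the integral $\int G_+(x-y)g(y)dy$ at $y=x/2$. For $y<x/2$ use the exponential factor in \eqref{G-def}. For $y>x/2$ use (ii) and $\la x-y\ra\le\la y\ra$.

For non-real $k$, moving the line to $\im p=\im k$ shows that the Fourier transform of $G_\pm$ is $(p+\zeta(e^{-p}-1))^{-1}$, where the pole at $p=0$ is understood as $(p\pm i0)^{-1}$. The denominator has no other real zero, and its modulus is at least $c(1+e^{-p})$ for large $|p|$. This proves the first part of (iv). In the second part, the Fourier transform of the bounded function $w-G_\pm g$ is supported at $0$. So this function is constant, and by (iii) it equals $w_0$.
\end{proof}

\section{The operator $L$}\label{direct}
In this section $u\in\cS$ is real, $L=L_0-u$ and $R(\mu)=(L-\mu)^{-1}$. The operator $R_0(\mu)u$ is Hilbert--Schmidt, so the essential spectrum of $L$ is $[0,\infty)$. The substitution $\psi=e^{ikx}m$ turns $L\psi=a(k)\psi$ into
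\begin{equation}\label{m-eq}
(\ell_km)(x):=Dm(x)+\zeta\bigl(m(x+i)-m(x)\bigr)-u(x)m(x)=0.
\end{equation}

\subsection{The Jost solutions}
Let $X=\{g:\la x\ra^{-2}g\in L^2\}$. By Lemma \ref{green}(ii), the operators $G_\pm u$ are Hilbert--Schmidt on $X$, uniformly for $k\in\Pi_\pm$. We define the \emph{Jost solutions} by
$$m_\pm(\cdot,k)=(I-G_\pm u)^{-1}1,\qquad f_\pm(x,k)=e^{ikx}m_\pm(x,k),$$
and we put
$$\alpha(k)=1+\frac i{a'(k)}\int u(y)m_-(y,k)\,dy.$$

\begin{lemma}\label{jost}
The Jost solutions have the following properties.
\begin{itemize}
\item[(i)] For $k\in\Pi_\pm$ the operator $I-G_\pm u$ has a uniformly bounded inverse. The function $m_\pm$ is continuous on $\RR\times\Pi_\pm$, is bounded by $C\la x\ra^2$, and tends to $1$ as $x\to\pm\infty$, uniformly in $k$. Also $m_\pm(x,-\infty)=1$.
\item[(ii)] For $k\in S$ the operator $I-G_+u$ is invertible unless $\lambda-2\pi i$ is an eigenvalue of $L$, and $I-G_-u$ is invertible unless $\lambda$ is an eigenvalue. The functions $m_\pm$ are meromorphic in $S$. Outside these points they belong to $\cA$, satisfy \eqref{m-eq}, and
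\begin{equation}\label{proportional}
m_-(x,k)=\alpha(k)m_+(x,k).
\end{equation}
\item[(iii)] For real $k$ the functions $um_\pm(\cdot,k)$ and all their $\xi$-derivatives are bounded in $\cS$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $\mu=\lambda-2\pi i$ and $K=R_0(\mu)u$. In the integrals which give $\tr(G_+u)^n$, $n\ge2$, the exponential factors from \eqref{G-def} cancel. Therefore the regularized determinants \cite[Ch.~9]{Si} coincide,
$${\det}_2(I-G_+u)={\det}_2(I-K).$$
The right side vanishes exactly when $\mu$ is an eigenvalue of $L$. The same argument applies to $G_-$, and the analytic Fredholm theorem gives meromorphy.

For $k\in\Pi_+$ we have $\im\mu\le-\pi$. For $0\le s\le1$ the operator $(I-sK)^{-1}=I+s(L_0-su-\mu)^{-1}u$ then has norm at most $1+\|u\|_\infty/\pi$. Integrating
$$\frac d{ds}\log{\det}_2(I-sK)=-s\tr K^2(I-sK)^{-1},$$
we get $|{\det}_2(I-K)|\ge c$. Carleman's inequality \cite[Ch.~XI]{DS} states that
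$$|{\det}_2(I-A)|\,\|(I-A)^{-1}\|\le\exp\tfrac12\bigl(1+\|A\|_{\mathrm{HS}}^2\bigr).$$
With $A=G_+u$ it gives the uniform bound for the inverse. The rest of (i) follows from $m_\pm=1+G_\pm um_\pm$ and Lemma \ref{green}(ii),(iii).

Next, $um_\pm=(I-uG_\pm)^{-1}u$, and a translation of $u$ translates $um_\pm$. So any derivative of $um_\pm$ in $x$, and for real $k$ also in $\xi$, is a finite sum of products of the operators
$$(I-uG_\pm)^{-1}=I+u(I-G_\pm u)^{-1}G_\pm\qquad\text{and}\qquad u^{(j)}\partial_\xi^nG_\pm,$$
applied to derivatives of $u$. These operators are bounded on $\la x\ra^{-M}L^2$ for all large $M$, uniformly for real $k$. This proves (iii), and it shows that $um_\pm\in\cS$ for non-real $k$. Lemma \ref{green}(iv) now gives $m_\pm\in\cA$ and \eqref{m-eq}. Finally, \eqref{G-1} gives $m_-=\alpha+G_+um_-$, which is \eqref{proportional}.
\end{proof}

\subsection{The resolvent of the operator $L$}
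\begin{proposition}\label{resolvent}
Let $k\in S$, and assume that $\lambda$ and $\lambda-2\pi i$ are not eigenvalues of $L$. Then, in the sense of distributions,
\begin{equation}\label{rank-one}
R(x,y;\lambda)-e^{-2\pi(x-y)}R(x,y;\lambda-2\pi i)=\frac i{a'(k)}f_+(x,k)\overline{f_+(y,\bar k)}.
\end{equation}
\end{proposition}
\begin{proof}
Both sides depend continuously on $u\in\cS$, so we may assume that $u$ has compact support. For $g\in C_0^\infty$ put
$$w_-=e^{-ikx}R(\lambda)e^{ikx}g,\qquad w_+=e^{-ikx-2\pi x}R(\lambda-2\pi i)e^{ikx+2\pi x}g.$$
The resolvent identity gives $w_\pm=G_\pm(g+uw_\pm)$, so $w_\pm\in X$. Put $h=g+uw_-$. By \eqref{G-1},
$$(I-G_+u)(w_--w_+)=\frac i{a'(k)}\int h,\qquad\text{so that}\qquad w_--w_+=\frac i{a'(k)}\,m_+(\cdot,k)\int h.$$
By Lemma \ref{green}(i), the function $n=m_+(\cdot,\bar k)$ satisfies $n=1+G_-(k)^*un$. Hence $\int h=\la h,n\ra-\la w_-,un\ra=\la g,n\ra$.
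\end{proof}

\begin{remark}
For the operator in \cite{FT}, conjugation by a quasi-constant does not change the spectral parameter. The analog of the left side of \eqref{rank-one} is then $R(x,y;\lambda)/\theta(x-y)$, and one gets a closed formula for the resolvent. Here the term $D$ in $L$ shifts $\lambda$ by $2\pi i$.
\end{remark}

\begin{lemma}\label{discrete}
The operator $L$ has finitely many negative eigenvalues, and they are simple. Write them as $a(k_j)$, where $k_j$ is the point \eqref{curve} with $\kappa=\kappa_j$ and $0<\kappa_1<\dots<\kappa_N<\pi$. Then $f_+(\cdot,k_j)$ is an eigenfunction. The non-real poles of $m_+$ are exactly the points $\bar k_j$. They are simple, and
\begin{equation}\label{residue}
\Res_{k=\bar k_j}m_+(x,k)=-i\gamma_je^{-2\kappa_jx}m_+(x,k_j),\qquad\gamma_j=\|f_+(\cdot,k_j)\|_{L^2}^{-2}.
\end{equation}
For every $x$ the function $m_+(x,\cdot)$ is tempered.
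\end{lemma}
\begin{proof}
On the curve \eqref{curve} we have $k=i\kappa+O(\kappa^2)$ as $\kappa\to0$. For $x>0$ write $R_0(x;\lambda)=e^{ikx}(G_+(x,k)+i/a'(k))$, and for $x<0$ use $R_0(x;\lambda)=\overline{R_0(-x;\lambda)}$. We see that $R_0(\cdot\,;\lambda)-1/\kappa$ stays bounded in $X$. So as $\lambda\to0^-$ the operator $|u|^{1/2}R_0(\lambda)|u|^{1/2}$ is the sum of a rank one operator and an operator with bounded Hilbert--Schmidt norm. By the Birman--Schwinger principle, the number of negative eigenvalues is finite.

At $k=k_j$ the left side of \eqref{rank-one} has a simple pole with residue $-P_j/a'(k_j)$, where $P_j$ is the eigenprojection. The function $m_+(\cdot,k)$ is holomorphic and non-zero at $k_j$. Hence $m_+$ has a simple pole at $\bar k_j$, and its residue $n_j$ satisfies
$$P_j(x,y)=-if_+(x,k_j)\,\overline{e^{i\bar k_jy}n_j(y)}.$$
Thus $P_j$ has rank one and equals $\gamma_jf_+(x,k_j)\overline{f_+(y,k_j)}$, which is \eqref{residue}. By Lemma \ref{jost}(ii) there are no other poles.

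In $\Pi_+$ the function $m_+(x,\cdot)$ is bounded. For non-real $k\in\Pi_-$ it equals $m_-/\alpha$, so it remains to estimate $1/\alpha$. By Lemma \ref{jost}(i) there are $g_\pm\in C_0^\infty$, supported far to the right and far to the left respectively, such that $|\la m_\pm(\cdot,k),g_\pm\ra|\ge\frac12$ for all $k\in\Pi_\pm$. Integrate \eqref{rank-one} against $e^{-ik(x-y)}\overline{g_+(x)}g_-(y)$. This gives
$$|\alpha(\bar k)|^{-1}\le C|a'(k)|\,(1+\|R(\lambda)\|),\qquad0<\im k\le\pi.$$
By Koebe's theorem, $\dist(\lambda,[0,\infty))\ge\frac14|a'(k)|\im k$. Hence away from the points $k_j$ the right side is at most $C(|a'(k)|+1/\im k)$.
\end{proof}

\subsection{The scattering data}\label{data}
For real $k\ne0$ we define the \emph{reflection coefficient}, in two normalizations, by
\begin{equation}\label{r-def}
r(k)=\frac i{a'(k^*)\alpha(k)}\int e^{-i\xi y}u(y)m_-(y,k)\,dy,\qquad\rho(\xi)=\sqrt{\frac{\nu(\xi)}{\nu(-\xi)}}\;r(k).
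\end{equation}
We show below that $\alpha(k)\ne0$. The function $r$ is rapid if and only if $\rho\in\cS$. The \emph{scattering data} of $u$ are
$$\mathbf s(u)=(\rho;\ \kappa_1,\dots,\kappa_N;\ \gamma_1,\dots,\gamma_N).$$
Consider the following conditions on such a set.
\begin{itemize}
\item[S1)] $\rho\in\cS$, $\rho(-\xi)=\overline{\rho(\xi)}$, and $|\rho(\xi)|<1$ for $\xi\ne0$.
\item[S2)] $N\ge0$, $0<\kappa_1<\dots<\kappa_N<\pi$, and all $\gamma_j>0$.
\item[S3)] Either $|\rho(0)|<1$, or $\rho(0)=-1$ and $1-|\rho|^2$ has a zero of order exactly two at $\xi=0$.
\end{itemize}

Given data satisfying S1), S2) and a real number $x$, we say that a periodic function $m(k)$ \emph{solves the problem} $(\mathrm P_x)$ if it has the following three properties.
\begin{itemize}
\item[P1)] It is holomorphic for non-real $k$, except for at most simple poles at the points $\bar k_j$. It is tempered, is bounded and continuous on $\Pi_+$, and is continuous up to $\RR\setminus\{0\}$ from below.
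\item[P2)] For real $k\ne0$, $\ m(k-i0)=m(k+i0)+r(k)e^{i\xi x}m(k^*+i0)$.
\item[P3)] $\Res_{k=\bar k_j}m(k)=-i\gamma_je^{-2\kappa_jx}m(k_j)$ for all $j$.
\end{itemize}
This is a precise form of the Riemann--Hilbert problem of \cite{KSA,KAS}.

\begin{proposition}\label{necessity}
The data $\mathbf s(u)$ satisfy {\rm S1)--S3)}, and $m_+(x,\cdot)$ solves $(\mathrm P_x)$.
\end{proposition}
\begin{proof}
Fix a real $k\ne0$. Let $E$ and $F_\pm$ be the rows with the two entries $|a'(l)|^{-1/2}e^{ilx}$ and $|a'(l)|^{-1/2}f_\pm(x,l)$, where $l=k,k^*$. Let $J$ be the diagonal matrix formed by the signs of $a'(k)$ and $a'(k^*)$, which are opposite. Then $F_\pm=E+\cG_\pm uF_\pm$, where $\cG_\pm$ is the convolution with $e^{\mp2\pi x}R_0(x;\lambda\mp2\pi i)$. By Lemma \ref{green}(i), $\cG_-^*=\cG_+$ and $\cG_--\cG_+=iEJE^*$. Therefore
$$F_-=F_+T,\qquad T=I+iJW,\qquad W=E^*uF_-.$$
The $2\times2$ matrix $F_-^*uF_-=W^*+F_-^*u\cG_-uF_-$ is Hermitian. So $W^*-W+iW^*JW=0$, which means that $T^*JT=J$. In particular, the diagonal entries $\alpha(k)$ and $\alpha(k^*)$ of $T$ have modulus at least $1$. By \eqref{nu} and \eqref{r-def},
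$$T=\begin{pmatrix}\alpha(k)&\alpha(k^*)\rho(-\xi)\\ \alpha(k)\rho(\xi)&\alpha(k^*)\end{pmatrix}.$$
Hence $\rho(-\xi)=\overline{\rho(\xi)}$, $\ 1-|\rho|^2=|\alpha|^{-2}$, and
\begin{equation}\label{scattering}
m_-(x,k)=\alpha(k)\bigl(m_+(x,k)+r(k)e^{i\xi x}m_+(x,k^*)\bigr).
\end{equation}
Since $m_+(x,k-i0)=m_-(x,k)/\alpha(k)$, this is P2). Properties P1), P3) and S2) follow from Lemmas \ref{jost} and \ref{discrete}.

Put $A(\xi)=i\int um_-\,dy$ and $b(\xi)=i\int e^{-i\xi y}um_-\,dy$. By Lemma \ref{jost}(iii), $A$ is smooth with bounded derivatives, $b\in\cS$, and $A(0)=b(0)$. We have
$$\alpha=1+\frac A{a'(k)},\qquad\alpha r=\frac b{a'(k^*)},\qquad|\alpha|\ge1.$$
So $\rho$ satisfies the Schwartz estimates away from $\xi=0$. If $A(0)=0$, then $\alpha$ and $\alpha r$ are smooth at $0$. In this case $\rho$ is smooth and $|\rho(0)|<1$. If $A(0)\ne0$, then
$$r=-\frac{\nu(-\xi)}{\nu(\xi)}\,\frac b{a'(k)+A},\qquad1-|\rho|^2=\frac{a'(k)^2}{|a'(k)+A|^2}.$$
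In this case $\rho$ is smooth and the second alternative in S3) holds.
\end{proof}

\section{The Marchenko equation}\label{inverse}
In this section we are given arbitrary data satisfying S1) and S2). The function $r$ and the points $k_j$ are defined by the second formula in \eqref{r-def} and by \eqref{curve}.

\subsection{The kernel}
For $-1\le\im y\le0$ and $0\le\im s\le1$ put
\begin{equation}\label{Omega}
\Omega(y,s)=\frac1{2\pi}\int r(l)e^{i(l^*s-ly)}dl+\sum_{j=1}^N\gamma_je^{i(k_js-\bar k_jy)}.
\end{equation}
In the variable $\xi=l^*-l$ the measure $r(l)\,dl$ becomes $\rho(\xi)\sqrt{\nu(\xi)\nu(-\xi)}\,d\xi$. So for real arguments $\Omega(y,s)=\overline{\Omega(s,y)}$. Introduce the weight $\sigma(y)=(1+e^{-2\pi y})^{-1/2}$.

\begin{lemma}\label{kernel}
For real $x$ and $0\le\eta,\eta'\le1$ the function
$$(y,s)\longmapsto\sigma(y)\,\Omega(x+y-i\eta,\,x+s+i\eta')\,\sigma(s)$$
belongs to $\cS(\RR^2)$ and depends smoothly on $x,\eta,\eta'$. As $x\to+\infty$, all Schwartz seminorms of this function and of its $x$-derivatives are $O(x^{-n})$ for every $n$, uniformly in $\eta,\eta'$.
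\end{lemma}
\begin{proof}
For the finite sum in \eqref{Omega} this holds because $0<\kappa_j<\pi$. Denote the integral by $\Omega_c$. The imaginary shifts multiply $r(l)$ by $e^{-\eta l-\eta'l^*}$, and derivatives multiply it by powers of $l$ and $l^*$. These operations keep it rapid, so it is enough to estimate $\Omega_c$ itself for real arguments.

Write $y=y_+-y_-$ and $s=s_+-s_-$, with positive and negative parts. Take $\phi=l^*s_+-ly_+$ as the phase and include the other exponential in the amplitude. Then
$$\partial_\xi\phi=\nu(-\xi)s_++\nu(\xi)y_+\ge c\la\xi\ra^{-1}(y_++s_+),$$
and the higher derivatives of $\phi$ are $O(y_++s_+)$. Integrating by parts $n$ times, we get
$$|\Omega_c(y,s)|\le C_n\frac{(1+y_-+s_-)^n}{(1+y_++s_+)^n}.$$
For $x\ge0$ it follows that
$$|\Omega_c(x+y,x+s)|\le C_n\frac{(1+y_-+s_-)^{2n}}{(1+x+y_++s_+)^n}.$$
The numerator is absorbed by the weights, since $|\sigma^{(j)}(y)|\le C_je^{-\pi y_-}$. Bounded negative values of $x$ only change the constants.
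\end{proof}

\subsection{The solvability}
Let $Y=\{B:\sigma B\in H^1(\RR)\}$ and $Y_\infty=\{B:\sigma B\in\cS\}$. For $0\le\im z\le1$ define
$$(\Omega\theta_zB)(y)=\int\Omega(y,s)\theta_z(s)B(s)\,ds.$$
The function $\theta_z/\sigma^2$ is bounded, apart from a term proportional to $(s-z)^{-1}$. So it is a bounded functional on $H^1\cap L^1$, continuous in $z$ in the closed strip and holomorphic inside. By Lemma \ref{kernel}, $\Omega\theta_z$ maps $Y$ continuously into $Y_\infty$. It is therefore of trace class on $Y$, and we put
$$\tau(z)=\det(I+\Omega\theta_z).$$
The \emph{Marchenko equation} for $B(z,\cdot)\in Y$ is
\begin{equation}\label{M}
B(z,y)+\Omega(y,z)+\int\Omega(y,s)\theta_z(s)B(z,s)\,ds=0,\qquad y\in\RR.
\end{equation}

\begin{proposition}\label{solvability}
For $0\le\im z\le1$ the operator $I+\Omega\theta_z$ is invertible on $Y$. Thus $\tau(z)\ne0$, and \eqref{M} has a unique solution, which belongs to $Y_\infty$.
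\end{proposition}
\begin{proof}
By the Fredholm alternative it is enough to show that $B+\Omega\theta_zB=0$ implies $B=0$. Such a function $B$ lies in $Y_\infty$. Put $K=\theta_zB$ and $d(k)=\int K(y)e^{iky}dy$ for $k\in\Pi_+$. Then
\begin{equation}\label{form}
\la\Omega K,K\ra=\frac1{2\pi}\int r(l)d(l^*)\overline{d(l)}\,dl+\sum_j\gamma_j|d(k_j)|^2,
\end{equation}
and this number is real.

Let first $0<\im z<1$. Then $K\in\sigma\cS$. Since $|\rho|\le1$, the Cauchy--Schwarz inequality and Plancherel's theorem bound the first term in \eqref{form} by $\|K\|^2$. Pairing the equation $(1-e^{-2\pi(y-z)})K+\Omega K=0$ with $K$, we obtain
$$e^{2\pi z}\int e^{-2\pi y}|K|^2dy=\|K\|^2+\la\Omega K,K\ra\ge0.$$
The number $e^{2\pi z}$ does not lie in $[0,\infty)$. Hence $K=0$.

Now let $z=x$ or $z=x+i$ with real $x$. The number $\la B,K\ra=-\la\Omega K,K\ra$ is real. By \eqref{SP} its imaginary part is $\mp\frac12|B(x)|^2$, so $B(x)=0$. Put $e(y)=e^{-2\pi(y-x)}$. Then $K=B/(1-e)$ is a smooth function, and
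\begin{equation}\label{homogeneous}
eK=K+\Omega K.
\end{equation}
By Lemma \ref{kernel}, $B=-\Omega K$ continues holomorphically to $-1<\im y<0$. So does $K$, and the functions $K(\cdot-i\eta)/\sigma$ are bounded in $\cS$ for $0\le\eta\le\frac12$. Consider the pairing
$$[g,K]=\int g\,\overline{(iK'-K)}\,dy+\int g(y-\tfrac i2)\,\overline{K(y-\tfrac i2)}\,dy,$$
which is the form of the operator $a(-D)$. The number $[K,K]$ is real. A shift of the contour gives $[e^{-i\bar ky},K]=\overline{a(k)d(k)}$ for $k\in\Pi_+$. Therefore
$$[\Omega K,K]=\frac1{2\pi}\int a(l)r(l)d(l^*)\overline{d(l)}\,dl+\sum_ja(k_j)\gamma_j|d(k_j)|^2.$$
This is also real, because $a(l^*)=a(l)$ and $a(k_j)\in\RR$. By \eqref{homogeneous}, $[eK,K]$ is real. On the other hand, $e(y-\frac i2)=-e(y)$ is real, and so
$$\im\,[eK,K]=-\re\int eK\overline{K'}\,dy=-\pi\int e|K|^2dy.$$
Hence $K=0$, and $B=0$.
\end{proof}

The solution is continuous in $z$ in the closed strip and holomorphic inside. For $z=x+i\eta$, write \eqref{M} as an equation for $B(z,x+\cdot)$. It contains the fixed distribution $\theta_{i\eta}$ and the translated kernel from Lemma \ref{kernel}. Hence $B(z,x+\cdot)$ is a smooth function of $x$ with values in $Y_\infty$. For large $x$ the Neumann series converges, and for all $j$ and $n$
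\begin{equation}\label{decay}
\partial_x^j\bigl[B(x+i\eta,x+\cdot)\bigr]=O(x^{-n})\quad\text{in }Y_\infty\quad\text{as}\quad x\to+\infty,
\end{equation}
uniformly in $0\le\eta\le1$.

\begin{remark}
For the Schr\"odinger operator $k^*=-k$, the kernel depends on $y+s$, and $\theta_x$ is the indicator function of $(x,\infty)$. With these replacements \eqref{M} is the classical Marchenko equation \cite{Ma,F64}. In our case, on the middle line $z=x+\frac i2$ the function $\theta_z(y)=(1+e^{-2\pi(y-x)})^{-1}$ is positive, and \eqref{M} is equivalent to an equation with a positive definite Hermitian operator.
\end{remark}

\subsection{The Riemann--Hilbert problem}
For $k\in\Pi_+$ and $0\le\im z\le1$ put
\begin{equation}\label{f-rep}
f(z,k)=e^{ikz}+\int\theta_z(y)B(z,y)e^{iky}dy,\qquad m(z,k)=e^{-ikz}f(z,k).
\end{equation}
The distribution $\theta_zB$ is the sum of a function from $\sigma\cS$ and a distribution with compact support. So $f$ is continuous on $\Pi_+$, and $r(l)f(z,l^*)$ is rapid together with its derivatives in $x=\re z$. Equation \eqref{M} says that
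\begin{equation}\label{B-rep}
B(z,y)=-\frac1{2\pi}\int r(l)f(z,l^*)e^{-ily}dl-\sum_j\gamma_jf(z,k_j)e^{-i\bar k_jy}.
\end{equation}
Substituting this into \eqref{f-rep} and using \eqref{theta-F}, we get for $0<\im k\le\pi$
\begin{equation}\label{f-cauchy}
f(z,k)=e^{ikz}+\frac1{2\pi i}\int\frac{e^{i(k-l)z}r(l)f(z,l^*)}{1-e^{l-k}}\,dl-i\sum_j\frac{\gamma_je^{i(k-\bar k_j)z}f(z,k_j)}{1-e^{\bar k_j-k}}.
\end{equation}

\begin{lemma}\label{RH}
Let $x$ be real.
\begin{itemize}
\item[(i)] The function $m(x,\cdot)$ extends to a solution of $(\mathrm P_x)$ which is bounded away from its poles and smooth up to the real axis from either side. Its limits are $m(x,-\infty)=1$ and $m(x,+\infty)=1+iB(x,x)$, and $|1+iB(x,x)|=1$.
\item[(ii)] Every solution $w$ of $(\mathrm P_x)$ is a constant multiple of $m(x,\cdot)$.
\end{itemize}
\end{lemma}
\begin{proof}
For $z=x$ formula \eqref{f-cauchy} reads
\begin{equation}\label{m-cauchy}
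m(x,k)=1+(\cC g)(k)+\sum_j\frac{n_j}{1-e^{\bar k_j-k}},
\end{equation}
where $g(k)=r(k)e^{i\xi x}m(x,k^*)$ is rapid and $n_j=-i\gamma_je^{-2\kappa_jx}m(x,k_j)$. The right side is the required extension, by C1) and C2). Its limit at $+\infty$ is $1+\frac1{2\pi i}\int g+\sum n_j$, which equals $1+iB(x,x)$ by \eqref{B-rep}.

Put $\Phi=\delta_x+\theta_xB(x,\cdot)$. Then $B(x,\cdot)=-\Omega\Phi$, so $\la B(x,\cdot),\Phi\ra$ is real. By \eqref{SP} this means that $\im B(x,x)=\frac12|B(x,x)|^2$, that is, $|1+iB(x,x)|=1$.

To prove (ii), let $g$ now denote the jump of $w$ and $n_j$ its residues. By P1) and P2), $g=O(\la\xi\ra^{-n})$ for all $n$. By C1) and Morera's theorem, the function
$$w-\cC g-\sum_j\frac{n_j}{1-e^{\bar k_j-k}}$$
satisfies the assumptions of Lemma \ref{liouville}. So it equals a constant $w_0$. Put $f_w(k)=e^{ikx}w(k)$ on $\Pi_+$, and define $B_w$ by the right side of \eqref{B-rep} with $f_w$ in place of $f$. By Plancherel's theorem $B_w\in Y$. By \eqref{theta-F},
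$$f_w(k)=w_0e^{ikx}+\int\theta_x(y)B_w(y)e^{iky}dy,\qquad0<\im k\le\pi,$$
and for real $k$ this holds in $L^2_{\mathrm{loc}}$. Substituting it into the definition of $B_w$ and using Parseval's identity, we get $B_w+w_0\Omega(\cdot,x)+\Omega\theta_xB_w=0$. By Proposition \ref{solvability}, $B_w=w_0B(x,\cdot)$. Thus $w=w_0m(x,\cdot)$ on $\Pi_+$, and hence everywhere.
\end{proof}

\subsection{The potential}
\begin{proposition}\label{potential}
The function
\begin{equation}\label{u-formula}
u(x)=-i\frac d{dx}\log\bigl(1+iB(x,x)\bigr)=-i\frac d{dx}\log\frac{\tau(x+i)}{\tau(x)}
\end{equation}
is real and smooth on $\RR$. As $x\to+\infty$, it decays faster than any power together with all derivatives. For $k\in\Pi_+$ the function $m(\cdot,k)$ from \eqref{f-rep} satisfies \eqref{m-eq} with this potential.
\end{proposition}
\begin{proof}
By \eqref{SP}, $\Omega\theta_{x+i}$ is obtained from $\Omega\theta_x$ by adding the rank one operator $B\mapsto-iB(x)\Omega(\cdot,x)$. Hence $\tau(x+i)/\tau(x)=1+iB(x,x)$. Reality of $u$ follows from Lemma \ref{RH}(i), and the decay from \eqref{decay}.

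Put $v(x,k)=\zeta m(x+i,k)=e^{-ikx}f(x+i,k)$. In \eqref{f-cauchy} with $z=x+i$ use the identity
$$\frac{e^{l-k}}{1-e^{l-k}}=\frac1{1-e^{l-k}}-1,$$
and the same identity with $\bar k_j$ in place of $l$. We find that
$$v(x,k)=\zeta+h(k)-h(+\infty),\qquad h=\cC\tilde g+\sum_j\frac{\tilde n_j}{1-e^{\bar k_j-k}},$$
where $\tilde g$ and $\tilde n_j$ are formed from $v$ in the same way as $g$ and $n_j$ in \eqref{m-cauchy} are formed from $m$. Thus $v$ extends to a periodic function which satisfies P2) and P3), and $v(x,+\infty)=0$.

If $a(k')=a(k)$, then $k'-k=e^{-k}-e^{-k'}$, and therefore
$$(D-e^{-k})\,e^{i(k'-k)x}=e^{i(k'-k)x}\,(D-e^{-k'})$$
as operators in $x$. Taking $(k,k')=(k,k^*)$ and $(k,k')=(\bar k_j,k_j)$, we see that $(D-\zeta)m$ also satisfies P2) and P3). In the sum $w=(D-\zeta)m+v$ the terms $\mp\zeta$ cancel. By C2), the remaining terms are bounded away from the poles. So $w$ solves $(\mathrm P_x)$, and by Lemma \ref{RH}(ii) we have $w=w_0(x)m$. The limit at $k=+\infty$ gives $Dm(x,+\infty)=w_0(x)m(x,+\infty)$. Hence $w_0=u$, which is \eqref{m-eq}.
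\end{proof}

\section{The inverse scattering theorem}\label{main}
\subsection{Uniqueness, reconstruction and characterization}
\begin{theorem}\label{theorem-1}
The map $u\mapsto\mathbf s(u)$ is a bijection from the space of real Schwartz functions onto the set of data satisfying {\rm S1)--S3)}. The inverse map is given by \eqref{Omega}, \eqref{M} and \eqref{u-formula}.
\end{theorem}
\begin{proof}
Let $u\in\cS$ be real. By Proposition \ref{necessity} its data satisfy S1)--S3). Let $m$ and $u_1$ be the functions \eqref{f-rep} and \eqref{u-formula} built from these data. The function $m_+(x,\cdot)$ solves $(\mathrm P_x)$ and has limit $1$ at $-\infty$. By Lemma \ref{RH}, $m_+(x,k)=m(x,k)$ for real $x$. For $\im k=\pi$ both sides are holomorphic in the strip $0<\im x<1$ and continuous in its closure, so they also coincide at $x+i$. They satisfy \eqref{m-eq} with the potentials $u$ and $u_1$, whence $(u-u_1)m=0$. Letting $\re k\to-\infty$, we get $u=u_1$. This proves injectivity and the reconstruction formula.

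Now take any data satisfying S1)--S3), and let $m$ and $u$ be constructed as in Section \ref{inverse}. We have to control them as $x\to-\infty$. As in the Schr\"odinger case \cite{F64}, we do this by passing to the data for the opposite end of the line. In the rest of the proof $\alpha$ is defined by
$$\alpha(k)=\prod_{j=1}^N\frac{\zeta-e^{-\bar k_j}}{\zeta-e^{-k_j}}\;\exp\bigl\{-\cC[\log(1-|\rho|^2)](k)\bigr\},$$
and for real $k$ it means the limit from below. Then $\alpha(-\infty)=1$, and $\alpha(k)\overline{\alpha(\bar k)}=1$ for non-real $k$. For real $k\ne0$ it follows that
\begin{equation}\label{alpha-real}
\alpha(k+i0)=1/\overline{\alpha(k)},\qquad|\alpha(k)|^{-2}=1-|\rho(\xi)|^2=1-r(k)r(k^*).
\end{equation}

If $|\rho(0)|<1$, then $\log(1-|\rho|^2)$ is rapid and C2) applies. If $\rho(0)=-1$, then by S3) it is the sum of a rapid function and $\chi(k)\log k^2$, where $\chi\in C_0^\infty$ equals $1$ near $0$. Near $k=0$ the functions $\cC[\chi\log k^2]\pm\log k$, taken for $\pm\im k>0$, have the same boundary values and form one holomorphic function. So in this case $k\alpha(k)$ from below and $\alpha(k)/k$ from above are smooth up to the real axis and do not vanish at $0$.

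In both cases $\alpha(k)/\alpha(k^*)$ is a smooth unimodular function of $\xi\in\RR$ with bounded derivatives. Hence the data
$$\tilde r(k)=-\overline{r(k)\alpha(k)/\alpha(k^*)},\qquad\tilde\kappa_j=\kappa_j,\qquad\tilde\gamma_j=\gamma_j^{-1}|\alpha'(\bar k_j)|^{-2}$$
satisfy S1) and S2). Denote by $\tilde m$ and $\tilde u$ the functions built from them in Section \ref{inverse}. Put $q(x,k)=\alpha(k)m(x,k)$. We claim that
\begin{equation}\label{reflection}
\tilde m(x,k)=\overline{q(-x,\bar k)}.
\end{equation}

The function $q$ is bounded and continuous on $\Pi_-$. Indeed, the zeros of $\alpha$ cancel the poles of $m$. If $\rho(0)=-1$, then $m(x,0-i0)=(1+r(0))m(x,0+i0)=0$, and this cancels the singularity of $\alpha$ at $0$. In $\Pi_+$ the function $q$ is continuous and bounded away from the points $k_j$, where it has at most simple poles.

Write P2) at $k$ and at $k^*$ and eliminate $m(x,k^*+i0)$. This gives
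$$(1-r(k)r(k^*))\,m(x,k+i0)=m(x,k-i0)-r(k)e^{i\xi x}m(x,k^*-i0).$$
Multiplying by $\alpha(k)$ and using \eqref{alpha-real}, we obtain
$$q(x,k+i0)=q(x,k-i0)+\overline{\tilde r(k)}\,e^{i\xi x}q(x,k^*-i0).$$
The residue of $\alpha$ at $k_j$ is $1/\overline{\alpha'(\bar k_j)}$, and by P3) we have $q(x,\bar k_j)=-i\alpha'(\bar k_j)\gamma_je^{-2\kappa_jx}m(x,k_j)$. Hence
$$\Res_{k=k_j}q(x,k)=i\tilde\gamma_je^{2\kappa_jx}q(x,\bar k_j).$$
These facts say that the right side of \eqref{reflection} solves $(\mathrm P_x)$ for the new data. Its limit at $-\infty$ is $1$, so \eqref{reflection} follows from Lemma \ref{RH}.

Take the limit of \eqref{reflection} at $k=+\infty$ and then the logarithmic derivative in $x$. We get $\tilde u(x)=u(-x)$. By Proposition \ref{potential}, both $u$ and $\tilde u$ decay rapidly at $+\infty$ together with all derivatives. Therefore $u\in\cS$.

It remains to compute $\mathbf s(u)$. Let $\im k=\pi$, so that $\bar k=k$ on the cylinder. By \eqref{decay}, $m(z,k)$ and $\tilde m(z,k)$ tend to $1$ as $\re z\to+\infty$, uniformly in the closed strip. Analytic continuation of \eqref{reflection} in $x$ gives $\tilde m(z,k)=\overline{\alpha(k)m(-\bar z,k)}$. So $m(\cdot,k)$ is bounded in the whole strip. By Proposition \ref{potential} and Lemma \ref{green}(iv), $m=1+G_+um$. Thus $m$ is the Jost solution $m_+$ of the potential $u$ for $\im k=\pi$, and by analyticity for all $k$.

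For $k\in\Pi_+$ the function $m_+(\cdot,k)$ is not identically zero. So the jump of $m_+$ determines $r$ through P2), and its poles and residues determine $\kappa_j$ and $\gamma_j$ through P3). Hence $\mathbf s(u)$ coincides with the given data.
\end{proof}

\begin{remark}
The second expression in \eqref{u-formula} is an analog of Dyson's formula \cite{Dy} for the Schr\"odinger operator. One of the two derivatives in that formula is replaced by the difference of the values on the two sides of the strip.
\end{remark}

\subsection{The Cauchy problem}
By \cite{ABFS}, for real $u_0\in H^s(\RR)$ with $s>\frac32$, equation \eqref{ILW} has a unique solution $u\in C(\RR;H^s)$ with $u(\cdot,0)=u_0$. If $u_0\in\cS$, then $u\in C^\infty(\RR;\cS)$. To see this, consider the spaces
$$Z_n=\{g:x^jg^{(l)}\in L^2\text{ for }j+l\le n\}.$$
Since $\omega'(p)=O(\la p\ra)$ and the higher derivatives of $\omega$ are bounded, $e^{it\omega(D)}$ is a strongly continuous group on each $Z_n$. Multiplication by $u_x$ is bounded on $Z_n$. So the linear equation $g_t=i\omega(D)g-2u_xg$, which $u$ satisfies, is uniquely solvable in every $Z_n$.

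\begin{theorem}\label{theorem-2}
Let $u_0$ be a real Schwartz function with scattering data $(\rho;\kappa_j;\gamma_j)$. Then the solution of \eqref{ILW} with $u(\cdot,0)=u_0$ is given for all real $x$ and $t$ by
$$u(x,t)=-i\frac\partial{\partial x}\log\frac{\det(I+\Omega_t\theta_{x+i})}{\det(I+\Omega_t\theta_x)},$$
where $\Omega_t$ is the kernel \eqref{Omega} built from the data
\begin{equation}\label{evolution}
\rho(\xi)e^{it\omega(\xi)},\qquad\kappa_j,\qquad\gamma_je^{4\kappa_j(1-\kappa_j\cot\kappa_j)t}.
\end{equation}
Conversely, for any data satisfying {\rm S1)--S3)} this formula defines a real Schwartz solution of \eqref{ILW}.
\end{theorem}
\begin{proof}
By Theorem \ref{theorem-1}, both statements follow once we show that \eqref{evolution} are the data of $u(\cdot,t)$. This law of evolution goes back to \cite{KSA,KAS} (see also \cite{PW}), and we verify it using their auxiliary equation. Put
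$$V=\frac{2D}{1-e^{-D}}\,u\in\cA,\qquad Q_k=-D^2+2(\zeta-1)D+V(x),$$
and let $\tilde Q_k$ be the same operator with $V(x+i)$ in place of $V(x)$. On $\cA$ the shift by $i$ intertwines $Q_k$ and $\tilde Q_k$. Using $V(x)-V(x+i)=2Du$ and $V-Du=D\coth(D/2)u$, we find that $\ell_kQ_k-\tilde Q_k\ell_k$ is the multiplication by
$$D\bigl(V-Du-2u-u^2\bigr)=-iu_t.$$

Let $k\in S$ be such that $\lambda$ and $\lambda-2\pi i$ are not real. Then $m_\pm$ exist for all $t$. The argument in the proof of Lemma \ref{jost}(iii) shows that $um_\pm$ is smooth in $t$ with values in $\cS$. So the function $w=\partial_tm_\pm-iQ_km_\pm$ belongs to $\cA$, tends to $0$ as $x\to\pm\infty$, and satisfies $\ell_kw=0$. By Lemma \ref{green}(iv) we have $w=G_\pm uw$, so $w=0$. Thus
\begin{equation}\label{time}
\partial_tm_\pm=iQ_km_\pm.
\end{equation}
Together with \eqref{proportional}, this shows that the function $\alpha$ of Section \ref{direct} does not depend on $t$. Its zeros in $\Pi_-$ are the poles $\bar k_j$ of $m_+$, so the $\kappa_j$ are conserved. By continuity, \eqref{time} holds in the sense of distributions for all $k\in\Pi_\pm$.

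If $a(k')=a(k)$ and $\xi=k'-k\ne0$, then $e^{-k'}=\zeta-\xi$ and $-\xi^2+2(\zeta-1)\xi=\omega(\xi)$. Hence $Q_ke^{i\xi x}=e^{i\xi x}(Q_{k'}+\omega(\xi))$. So for $k'\in\Pi_+$ the function
$$n(x,t)=e^{i\xi x+i\omega(\xi)t}m_+(x,t,k')$$
satisfies $n_t=iQ_kn$, and it is not identically zero for any $t$. By \eqref{scattering} and \eqref{residue},
\begin{gather*}
\alpha(k)^{-1}m_-(x,t,k)-m_+(x,t,k)=r(k,t)e^{i\xi x}m_+(x,t,k^*),\\
i\alpha'(\bar k_j)^{-1}m_-(x,t,\bar k_j)=\gamma_j(t)e^{-2\kappa_jx}m_+(x,t,k_j).
\end{gather*}
In each line the right side has the form $\beta(t)n$ with continuous $\beta$, and the left side satisfies the same equation as $n$. Testing against functions of $x$, we conclude that $\beta$ is constant. Thus $r(k,t)=r(k,0)e^{it\omega(\xi)}$ and $\gamma_j(t)=\gamma_j(0)e^{it\omega(2i\kappa_j)}$. Since $i\omega(2i\kappa)=4\kappa(1-\kappa\cot\kappa)$, this is \eqref{evolution}.
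\end{proof}

\begin{remark}
For $\rho=0$, formula \eqref{theta-F} gives
$$\tau(z)=\det\Bigl(\delta_{jl}+\frac{i\gamma_le^{i(k_j-\bar k_l)z}}{1-e^{\bar k_l-k_j}}\Bigr)_{j,l=1}^N,$$
and we recover the multi-soliton solutions (cf.\ \cite{JE,CL}). By Theorem \ref{theorem-1} there are no other reflectionless Schwartz potentials. For $N=1$ we have $\tau(z)=1+\gamma e^{i\kappa-2\kappa z}/(2\sin\kappa)$, and Theorem \ref{theorem-2} gives the solitary wave of \cite{J},
$$u(x,t)=\frac{2\kappa\sin\kappa}{\cosh2\kappa(x-x_0-ct)+\cos\kappa},\qquad c=2-2\kappa\cot\kappa,\qquad e^{2\kappa x_0}=\frac\gamma{2\sin\kappa}.$$
\end{remark}

\end{document}
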